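\documentclass[a4paper,12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sC}{{}^*\C}
\newcommand{\K}{\mathbf{K}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\h}{\hbar}
\newcommand{\vv}{\mathrm{v}}
\newcommand{\se}{\mathrm{se}}
\newcommand{\shd}{\mathcal{D}}
\newcommand{\she}{\mathcal{E}}
\newcommand{\shl}{\mathcal{L}}
\newcommand{\shm}{\mathcal{M}}
\newcommand{\shn}{\mathcal{N}}
\newcommand{\sho}{\mathcal{O}}
\newcommand{\shp}{\mathcal{P}}
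\newcommand{\shq}{\mathcal{Q}}
\newcommand{\shw}{\mathcal{W}}
\newcommand{\stkw}{\mathsf{W}}
\newcommand{\Perv}{\mathsf{Perv}}
\newcommand{\Hol}{\mathsf{Mod}_{\Lambda,\mathrm{hol}}}
\newcommand{\msh}{\mu\mathsf{sh}}
\newcommand{\mhom}{\mu hom}
\newcommand{\shHom}{\mathcal{H}om}
\newcommand{\hL}{\widehat\Lambda}
\newcommand{\isoto}{\xrightarrow{\sim}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\MS}{SS}
\DeclareMathOperator{\Hom}{Hom}

\title[Riemann--Hilbert on symplectic manifolds]{On the Riemann--Hilbert correspondence for complex symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider an arbitrary Lagrangian subvariety $\Lambda$ of a complex symplectic manifold $X$. By giving the deformation parameter an infinitesimal value, we enlarge the deformation-quantization algebroid of $X$ to an algebroid over an algebraically closed field $\K$. We prove that its holonomic modules along $\Lambda$ are anti-equivalent to the perverse microsheaves on $\Lambda$ with coefficients in $\K$. Every holonomic deformation-quantization module thus has a microsheaf of solutions. On regular holonomic modules, the solution functor is fully faithful after extension of scalars.
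\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Two kinds of categories are attached to a Lagrangian subvariety $\Lambda$ of a complex symplectic manifold $X$. The first consists of the holonomic modules along $\Lambda$ over the deformation-quantization algebroid $\stkw_X$ of~\cite{PS04}. It is linear over a field $\kk$ of Laurent series in $\h$. The second belongs to real symplectic topology, and consists of the microsheaves on $\Lambda$ (see~\cite{KS90,NS20}). These serve as a model for the Fukaya category of a neighborhood of $\Lambda$. Kontsevich and Soibelman~\cite{KoS24} predict that the two sides agree, and call this the local Riemann--Hilbert correspondence.

For smooth $\Lambda$, regular holonomic modules are twisted local systems by~\cite{DS07}, and the morphisms between modules along two smooth Lagrangians are computed in~\cite{GS23}. For singular $\Lambda$, D'Agnolo and Kashiwara~\cite{DK11} lift $\Lambda$ to a contactification and consider regular holonomic microdifferential modules there. These have a topological description by~\cite{CKNS24}, which globalizes~\cite{And94,Was05} and also treats $\C^\times$-equivariant $\stkw_X$-modules. But the forgetful functor from microdifferential modules to regular holonomic $\stkw_X$-modules is neither full nor locally essentially surjective~\cite[\S A.2]{DK11}. On cotangent bundles, Kuwagaki~\cite{Kuw22} obtains a correspondence over a Novikov ring for $\h$-differential equations satisfying a summability condition.

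\medskip

In this paper we formulate and prove the local correspondence for every $X$ and every $\Lambda$. We construct a field extension $\K$ of $\kk$ and a $\K$-algebroid $\stkw^\se_X$ containing $\stkw_X$, whose symbols have subexponential growth in $1/\h$. Our main result, Theorem~\ref{thm:RH}, is an equivalence
\[
\Perv_\Lambda(\K)^{\mathrm{op}}\isoto\Hol(\stkw^\se_X)
\]
between perverse microsheaves and holonomic $\stkw^\se_X$-modules. By Theorem~\ref{thm:Sol}, any holonomic $\stkw_X$-module $\shn$ induces a holonomic $\stkw_X^\se$-module, and hence has a microsheaf of solutions $\Sol(\shn)$. If $\shn$ and $\shn'$ are regular, Theorem~\ref{thm:ff} gives
\[
\K\otimes_\kk\shHom_{\stkw_X}(\shn,\shn')\isoto\shHom(\Sol(\shn'),\Sol(\shn)).
\]
So $\stkw^\se_X$ plays the part that operators of infinite order play in the classical correspondence~\cite{KK81,Meb84}. Example~\ref{ex:irr} shows that some enlargement of $\stkw_X$ is necessary.

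As in~\cite{DK11}, symbols in $\stkw_X$ satisfy the growth conditions of microdifferential operators. We do not treat its formal completion, nor derived categories, nor the comparison of microsheaves with Floer theory.

\medskip

Here is the idea of the proof. We set $\h=1/\nu$, where $\nu$ tends to infinity along an ultrafilter. In a generic Darboux chart, a holonomic module becomes a sequence of connections which are flat up to exponentially small errors. The growth rates of their solutions define a family of filtrations on a vector space. A perverse microsheaf is also such a family, over $\K$. Two facts are needed to match them. First, near a turning point of any type, finitely many bases of solutions suffice to split all the filtrations. We deduce this from resolution of singularities and a maximum principle. Second, every perverse microsheaf comes from a sequence of connections. We prove this by $L^2$ estimates.

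Several ingredients come from earlier work. Subexponential symbols are due to Sj\"ostrand~\cite{Sjo82}, and subexponential functions are used for a similar purpose in~\cite{Kuw22}. Recording growth by a sheaf in one more variable goes back to~\cite{Tam18,DK16}. Limits of WKB problems along ultrafilters are studied on curves in~\cite{KNPS15}, as maps to buildings.

\medskip

The plan is the following.

Section~\ref{se:alg} introduces $\stkw^\se_X$ and its holonomic modules.

Section~\ref{se:micro} defines perverse microsheaves and describes them by filtrations.

Section~\ref{se:wkb} proves the two facts mentioned above.

Section~\ref{se:RH} establishes the equivalence.

Section~\ref{se:DQ} applies it to $\stkw_X$-modules.

\section{Subexponential quantization}\label{se:alg}

After fixing our conventions on the growth of sequences, we define the algebroid $\stkw_X^\se$ and its holonomic modules.

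\subsection{Growth of sequences}

Fix a non-principal ultrafilter on the set of positive integers $\nu$. Limits in $\nu$ are taken along it, and ``for most $\nu$'' means for all $\nu$ in one of its sets. We identify sequences which agree for most $\nu$, and usually omit the index. Sequences of complex numbers then form an algebraically closed field $\sC$. For a sequence $a$ of numbers or matrices, set
\[
\vv(a)=\lim\nu^{-1}\log|a_\nu|\in[-\infty,+\infty].
\]
We call $a$ \emph{subexponential} if $\vv(a)\le0$, also written $|a|\le e^{o(\nu)}$, and \emph{negligible} if $\vv(a)<0$.

Subexponential numbers form a valuation ring $\mathfrak o\subset\sC$. Its residue field $\K$ is algebraically closed. A maximal subfield of $\mathfrak o$ containing $\C$ maps isomorphically onto $\K$. We fix one, and regard $\K$ as a subfield of $\sC$.

For a sequence $g$ of holomorphic functions on a common neighborhood of a point $x$, let $\vv_x(g)$ be the infimum of $\vv(\sup_W|g|)$ over the neighborhoods $W$ of $x$. If $h$ is continuous, the inequality $\vv_x(g)\le h(x)$ on an open set means that $|g|\le e^{\nu h+o(\nu)}$ uniformly on compact subsets. Denote by $\sho^\flat$ the sheaf whose germs are the sequences that are uniformly subexponential on some neighborhood, and by $\sho^\se$ its quotient by the locally negligible ones. By the two constants theorem, a section of $\sho^\se$ on a connected open set is zero as soon as it is zero near one point. Let $\shd^\se$ be the ring of differential operators of finite order with coefficients in $\sho^\se$.

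\subsection{The algebroid}

On $T^*\C^n$, with coordinates $(x;u)$, let $\shw(0)$ be the sheaf of series $a=\sum_{j\ge0}a_j(x,u)\h^j$ with local bounds
\begin{equation}\label{eq:gev}
|a_j|\le A\,C^jj!.
\end{equation}
The product is $\sum_\alpha\h^{|\alpha|}\partial_u^\alpha a\,\partial_x^\alpha b/\alpha!$, so that $u_i=\h\partial_{x_i}$. The algebra $\shw=\shw(0)[\h^{-1}]$ has center $\kk$, and is the local model of $\stkw_X$.

Let $\shw^\flat$ be the sheaf of rings whose germs are sequences of sections of $\shw(0)$ satisfying \eqref{eq:gev} on a common neighborhood, with $A$ subexponential and $C$ independent of $\nu$. Set
\[
\shw^\se=\shw^\flat/(\nu\h-1).
\]

\begin{lemma}\label{lem:eval}
\begin{itemize}
\item[(i)] If $a\in\shw^\flat$ satisfies \eqref{eq:gev} and $0<\delta\le1/2C$, then $a$ and $a'=\sum_{j<\delta\nu}a_j\nu^{-j}$ have the same class in $\shw^\se$.
\item[(ii)] A symbol $b\in\shw^\flat$ independent of $\h$ has class zero if and only if it is negligible.
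\end{itemize}
\end{lemma}

\begin{proof}
(i) One has $a-a'=(\h-\nu^{-1})\sum c_k\h^k$, where
\[
c_k=\sum_{k<j<\delta\nu}a_j\nu^{k+1-j}-\sum_{\delta\nu\le j\le k}a_j\nu^{k+1-j}.
\]
In both sums $j!\,\nu^{k+1-j}\le(k+1)!\,\delta^{j-k-1}$. Hence $|c_k|\le2A\delta^{-k-1}(k+1)!$.

\smallskip\noindent(ii) The series $b/(1-\nu\h)=\sum\nu^jb\h^j$ lies in $\shw^\flat$ exactly when $|b|\le A\inf_j(C/\nu)^jj!$ for some $C$ and some subexponential $A$.
\end{proof}

In particular there are ring morphisms $\kk\to\K$ and $\shw\to\shw^\se$, and $\shw^\se$ contains the inverse image of $\shd^\se$.

\begin{lemma}\label{lem:ext}
A filtered $\kk$-algebra isomorphism $\varphi$ of $\shw$ over a symplectic transformation extends termwise to $\shw^\flat$, and hence to $\shw^\se$.
\end{lemma}

\begin{proof}
A stalk of $\shw(0)$ is a countable union of Banach spaces defined by \eqref{eq:gev}. It is a local ring, and the linear forms vanishing on a power of its maximal ideal are the finite combinations of Taylor coefficients. These forms are continuous, separate points, and are preserved by $\varphi$. So $\varphi$ has closed graph. By Grothendieck's factorization theorem, it maps each of the Banach spaces continuously into another one.
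\end{proof}

Recall from~\cite[\S4.2]{DK11} that $\stkw_X$ is glued from copies of $\shw$ by such isomorphisms and by invertible elements of $\shw$. By Lemma~\ref{lem:ext}, the same data glue the algebras $\shw^\se$. We denote by $\stkw^\se_X$ the resulting $\K$-algebroid.

\subsection{Holonomic modules}\label{sse:hol}

From now on $\Lambda$ is a closed Lagrangian subvariety of $X$, and $\dim X=2n$. By~\cite[\S2.5]{DK11}, a neighborhood of $\Lambda$ has a contactification $\rho\colon Y\to X$ in which $\Lambda$ lifts homeomorphically to a Lagrangian subvariety $\Gamma$. The germ of $(\rho,\Gamma)$ along $\Lambda$ is unique.

A \emph{chart} is a local isomorphism of $\rho$ with the standard contactification
\[
P^*(\C^n\times\C)\supset\{\tau\ne0\}\to T^*\C^n,\qquad(x,t;\xi,\tau)\mapsto(x;\xi/\tau).
\]
In a chart, $\shw$ is the algebra of microdifferential operators commuting with $\h=\partial_t^{-1}$. The lift $\Gamma$ is given by $t+f=0$, where $f$ is a continuous function on $\Lambda$ with $df=u\,dx$ on the smooth locus.

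A \emph{change of charts} is a quantized contact transformation $\varphi$ over the transition map, preserving $\h$ and the formal adjoint. Changes of charts exist locally. Those from a chart to itself are the maps $\Ad(b)$, for a unique $b\in\shw(0)$ of principal symbol $1$ with $b^*b=1$ (see~\cite[\S5.3]{DK11}). Thus a $\stkw_X$-module near $\Lambda$ consists of a $\shw$-module in each chart and a $\varphi$-linear isomorphism for each $\varphi$. These must be compatible with restriction and composition, and $\Ad(b)$ must act as $b$. The same holds for $\stkw_X^\se$.

Write $\pi(x,u)=x$. A chart is \emph{adapted} at $p\in\Lambda$ if $p$ is isolated in its fiber of $\pi|_\Lambda$. A generic linear symplectic transformation makes any chart adapted. When working near $p$, we translate and shrink so that $p=(0,0)$, $f(p)=0$, and
\[
\pi\colon\Lambda\to U
\]
is a finite map onto a ball, with $\pi^{-1}(0)=\{p\}$. It is a covering outside a hypersurface $\Delta\subset U$, which we enlarge when convenient. Off $\Delta$, the function $f$ has local holomorphic \emph{branches} $f_j$. Branches on different sheets have different differentials.

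A property holds \emph{generically} if it holds outside a nowhere dense analytic subset. Near a smooth point of $\Lambda$ there is a simple $\shw$-module $\shl$ along $\Lambda$, unique up to local isomorphism. Where $\Lambda$ is the graph of $df$, it is $\shw/\sum_i\shw(u_i-\partial_if)$.

\begin{definition}\label{def:hol}
A $\stkw^\se_X$-module $\shm$ supported on $\Lambda$ is \emph{holonomic} if
\begin{itemize}
\item[(i)] generically on $\Lambda$, it is locally isomorphic to $(\shw^\se\otimes_\shw\shl)^m$ for an integer $m\ge0$, called its multiplicity;
\item[(ii)] each $p\in\Lambda$ has an adapted chart in which the $\sho^\se$-module $\pi_*\shm$ is a direct summand of $(\sho^\se)^N$ for some $N$.
\end{itemize}
Denote by $\Hol(\stkw^\se_X)$ the stack of these modules.
\end{definition}

\section{Microsheaves}\label{se:micro}

We recall how microsheaves transform under changes of charts, and attach a $\stkw_X$-module to each perverse microsheaf. We then describe perverse microsheaves in an adapted chart. Our reference for sheaves is~\cite{KS90}.

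\subsection{Review on contact transformations}

For a field $R$, let $\msh(R)$ be the stack on $T^*\C^{n+1}$ associated with the localized categories $\mathbf D^{\mathrm b}(R_{\C^{n+1}};W)$. Its sheaves of morphisms are $H^0\mhom$. We use the following facts from~\cite[Ch.~VII and \S11.4]{KS90} and~\cite[Ch.~II]{SKK73}.

Let $\Omega$ be the sheaf of holomorphic forms on $\C^{n+1}\times\C^{n+1}$ of top degree in the second factor, shifted by $[n+1]$. A microdifferential operator is a microlocal morphism $\C_{\mathrm{diag}}\to\Omega$. Through integration along the fibers, it acts on $\sho$ in $\msh(\C)$.

Similarly, a quantized contact transformation $\varphi$ over $\chi$ locally has a kernel $L_\varphi$, simple along the graph of $\chi$, and a nonzero microlocal morphism $s_\varphi\colon L_\varphi\to\Omega$ with $\varphi(P)s_\varphi=s_\varphi P$ for all $P$. Convolution with $L_\varphi$ is an equivalence of stacks over $\chi$, and $s_\varphi$ induces a $\varphi$-linear isomorphism $L_\varphi\circ\sho\simeq\sho$. The equations for $s_\varphi$ form a simple holonomic system, whose solutions form a line. So the pair $(L_\varphi,s_\varphi)$ is unique up to a unique isomorphism. In particular these pairs are compatible with composition, and the pair of $\Ad(b)$ is $(\C_{\mathrm{diag}},b)$.

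\begin{lemma}\label{lem:flat}
Microdifferential operators act on $\sho^\flat$ in $\msh(\K)$, and $s_\varphi$ induces a $\varphi$-linear isomorphism $L_\varphi\circ\sho^\flat\simeq\sho^\flat$. These morphisms commute with $\mathfrak o$ and are compatible with composition.
\end{lemma}

\begin{proof}
Consider the sequences of smooth forms each of whose derivatives is locally subexponential. They form a soft resolution of $\sho^\flat$ by $\mathfrak o$-modules, since the Dolbeault lemma is proved by continuous linear operators. Multiplication by a fixed form and integration along fibers are defined on it termwise, and satisfy the formulas of Fubini and Cauchy. The construction of the morphisms above, and the proof of their compatibility with composition, use nothing else. The morphism given by $s_\varphi$ has as inverse the one given by $s_{\varphi^{-1}}$.
\end{proof}

The same proof applies to holomorphic functions with values in a Banach space, functorially in that space.

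\subsection{Perverse microsheaves}

In a chart, consider the real conic Lagrangian
\[
\hL=\{(x,t;\tau u,\tau);\ (x,u)\in\Lambda,\ \re(t+f)=0,\ \tau>0\}.
\]
It is preserved by transition maps. We embed $\Lambda$ in $\hL$ by $t=-f$, $\tau=1$.

\begin{definition}
A \emph{microsheaf on $\Lambda$} consists of an object $F$ of $\msh(\K)|_\Lambda$ with microsupport in $\hL$ in each chart, and an isomorphism $L_\varphi\circ F\simeq F'$ for each change of charts. These must be compatible with restriction and composition, and be the identity for $\varphi=\Ad(b)$.

It is \emph{perverse} if generically, in a chart where $\Lambda$ is a graph, it is locally isomorphic to $\K^m_{\{\re(t+f)<0\}}$ for an integer $m\ge0$, called its multiplicity. Denote by $\Perv_\Lambda(\K)$ the stack of perverse microsheaves.
\end{definition}

The last condition does not depend on the chart. Indeed, $L_\varphi$ takes $F=\C_{\{\re(t+f)<0\}}$ to a shift of a sheaf of the same form. The shift is zero, since $\mhom(F,\sho)$ is nonzero and concentrated in degree zero along $\hL$. Thus a perverse microsheaf is locally determined by its expression in a single chart.

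\begin{remark}
The proof of~\cite[Theorem~1.1]{CKNS24} identifies the gluing data $L_\varphi$ with those of the canonical microsheaf category of~\cite{CKNS22} on the symplectization of $Y$, which is defined topologically. This is not used below.
\end{remark}

For $F\in\Perv_\Lambda(\K)$, set in each chart
\[
\shq(F)=\ker\bigl(\partial_t-\nu\colon H^0\mhom(F,\sho^\flat)\to H^0\mhom(F,\sho^\flat)\bigr)\big|_\Lambda.
\]
By Lemma~\ref{lem:flat}, these sheaves form a $\stkw_X$-module with a commuting action of $\K$.

\subsection{Stokes data}

Fix an adapted chart at $p$. A \emph{filtration} of a finite dimensional $\K$-vector space $V$ is a function of the form $|\sum c_jb_j|=\max\{|b_j|;\ c_j\ne0\}$, for some basis $(b_j)$ and real numbers $|b_j|$. Such a basis is said to \emph{split} it.

\begin{definition}
A \emph{Stokes datum} along $\Lambda$ is a finite dimensional $\K$-vector space $V$ with filtrations $|\cdot|_x$, for $x\in U$, such that:
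\begin{itemize}
\item[(S1)] for some $C$, one has $|w|_x\le|w|_y+C|x-y|$ for all $w,x,y$;
\item[(S2)] locally off $\Delta$, a single basis splits all the filtrations, and $|b_j|_x=\re f_j(x)$ for some branches $f_j$, repetitions being allowed.
\end{itemize}
Morphisms are the linear maps $g$ with $|gw|_x\le|w|_x$ for all $w$ and $x$.
\end{definition}

By continuity, $|w|_0=0$ for all $w\neq0$. Let $F_V$ be the subsheaf of the constant sheaf $V$ on $U\times\C$ with stalks
\[
(F_V)_{(x,t)}=\{w\in V;\ |w|_x+\re t<0\}.
\]

\begin{proposition}\label{pro:stokes}
Let $V$ be a Stokes datum.
\begin{itemize}
\item[(i)] Outside the zero section $\MS(F_V)\subset\hL$, and $F_V$ is perverse.
\item[(ii)] Near any $x\in U$, the datum $V$ is a direct sum of Stokes data along the germs of $\Lambda$ at the points above $x$.
\item[(iii)] For any sheaf $G$ of $\K$-vector spaces, $H^0\mhom(F_V,G)_p$ is the cokernel of $V^*\otimes G_0\to\shHom(F_V,G)_0$.
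\item[(iv)] The functor $V\mapsto F_V$ is an equivalence from germs at $0$ of Stokes data to the stalk of $\Perv_\Lambda(\K)$ at $p$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) By (S1), $F_V$ comes from the topology of the cone $\{\re t\le-C|x|\}$. So $\tau\in\R$ and $|\xi|\le C\tau$ on $\MS(F_V)$, by~\cite[\S5.2]{KS90}. Let $S$ be the part of $\MS(F_V)$ outside $\hL$ and the zero section. By (S2) it lies above $\Delta$.

Suppose $S\ne\varnothing$, and let $\Delta'\subset\Delta$ be the smallest analytic set containing its projection. Choose $q\in S$ above a smooth point of $\Delta'$, and a holomorphic function $g$ vanishing on $\Delta'$ with $dg\ne0$ there. For generic $c\in\C$, the line $q+\R c\,dg$ misses $\hL$. It is a Hamiltonian curve of $\re(cg)$, a function vanishing on $S$. By the involutivity theorem~\cite[\S6.5]{KS90} the line is contained in $S$. This contradicts $|\xi|\le C\tau$. Perversity follows from (S2).

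\smallskip\noindent(ii) We first describe a cut-off. Let $F$ be a complex with $\MS(F)\subset\hL$ near a point $q\in\hL$ above $z$. The ray of $q$ is isolated in the fiber of $\hL$. The refined cut-off lemma~\cite[\S6.1]{KS90} gives a morphism $F'\to F$, invertible at $q$, such that near $z$ the nonzero part of $\MS(F')$ lies in the germ of $\hL$ along this ray. Take a box $B$ around $z$, much thinner in $x$ than in $t$. Then $F'$ is constant along $\im t$, and equals a constant complex $N$ on the right end of $B$, where $\re t$ is largest. Since $\tau>0$ on $\hL$, one has $R\Gamma(B;F')\simeq N$. Let $F^q$ be the cone of $N_B\to F'$. It vanishes on the right end, and is isomorphic to $F$ at $q$.

Now grade $V$ by the values of $|\cdot|_x$, using a splitting basis. By (S1), this is a decomposition of all the nearby filtrations. So we may assume that $|\cdot|_x$ takes one value $c$ on nonzero vectors. Apply the cut-off to $F_V$ at the rays $q$ above $z=(x,-c)$. As $R\Gamma(B;F_V)=0$, we get a morphism $\bigoplus_qF^q\to F_V$. Near $z$ its cone is constant and vanishes on the right, so it is zero. Endomorphisms of $F_V$ on a box are linear maps preserving the filtrations, whence the decomposition. This argument uses only (S1) and the bound on the microsupport. Applied off $\Delta$, it shows that these two conditions imply (S2).

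\smallskip\noindent(iii) By (i), $F_V$ is $\R$-constructible and has at most one ray of microsupport above $0$. On each line in the direction of $\re t$, the sheaf $V/F_V$ is an iterated extension of constant sheaves on half-open intervals. So $R\Gamma_c(B;V/F_V)=0$, and the stalk of $R\shHom(F_V,\K)$ at $0$ is $V^*$. The claim follows from Sato's triangle
\[
R\shHom(F_V,\K)_0\otimes G_0\to R\shHom(F_V,G)_0\to\mhom(F_V,G)_p\xrightarrow{+1}.
\]

\smallskip\noindent(iv) Full faithfulness follows from (iii), since $(F_{V'})_0=0$. Let $F$ be perverse. Replace it by $F^p$, and view it on the space of $(x,\re t)$. For $C$ large and $\varepsilon$ small, it extends by a constant complex $V$ to the open cone $\{\re t+C|x|<\varepsilon\}$. There it comes from the topology of $\{\re t\le-C|x|\}$, by~\cite[\S5.2]{KS90}. So there are compatible maps between stalks
\[
F_{(x,c)}\to F_{(x',c')}\to V,\qquad c'+C|x-x'|\le c.
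\]
Suppose that $x\notin\Delta$ and that $\re f$ separates the points above $x$. As $c$ decreases, $F_{(x,c)}$ starts from zero, and by perversity each jump has a cone $\K^m$ in degree zero. So $V$ is a finite dimensional vector space and $F_{(x,c)}$ is a subspace. Any stalk is an inductive limit of stalks of this kind. Hence $F=F_V$ for filtrations satisfying (S1), and we saw in (ii) that (S2) follows.
\end{proof}

\section{WKB systems}\label{se:wkb}

This section contains the analytic part of the proof. Working in an adapted chart at $p$, we compare Stokes data with $\shd^\se$-modules. All statements concern germs at $0\in U$.

\subsection{Systems and their modules}

\begin{definition}
A \emph{system} of rank $r$ is a pair of sequences of holomorphic matrices $\Psi$ and $Z$ on $U$, of sizes $N\times r$ and $r\times N$, such that $Z\Psi=1$ and
\begin{equation}\label{eq:type}
\vv_{(x,y)}\bigl(\Psi(x)Z(y)\bigr)\le C|x-y|
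\end{equation}
for some $C$. Its \emph{module} is the sheaf of sequences of holomorphic rows $\psi$ with $\psi Z$ subexponential, modulo those with $\psi Z$ negligible.
\end{definition}

The map $\psi\mapsto\psi Z$ identifies the module with the direct summand $(\sho^\se)^N\Psi Z$ of $(\sho^\se)^N$. It is generated by the rows of $\Psi$. By Cauchy's inequality $(\partial_i\Psi)Z$ is subexponential, so that differentiation of rows makes it a $\shd^\se$-module. For example, the system $(e^{\nu f_j},e^{-\nu f_j})$ has module $\sho^\se e^{\nu f_j}$.

\begin{lemma}\label{lem:mor}
Any $\shd^\se$-linear morphism from the module of $(\Psi,Z)$ to that of $(\Psi',Z')$ is locally $\psi\mapsto\psi g$, for a constant matrix $g$ over $\sC$ with $\Psi gZ'$ subexponential.
\end{lemma}

\begin{proof}
Let $\widetilde\Psi$ represent the images of the rows of $\Psi$, and set $G=Z\widetilde\Psi$. The morphism is $\psi\mapsto\psi G$. Since it commutes with derivations, $\Psi(dG)Z'$ is negligible. Then
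\[
\Psi(x)\bigl(G(x)-G(x_0)\bigr)Z'(x)=\int_{x_0}^x\Psi(x)Z(y)\cdot(\Psi\,dG\,Z')(y)\cdot\Psi'(y)Z'(x)
\]
is negligible near $x_0$ by \eqref{eq:type}. Take $g=G(x_0)$.
\end{proof}

We say that a $\shd^\se$-module \emph{has exponents in $\Lambda$} if it is locally isomorphic off $\Delta$ to $\bigoplus_{j=1}^r\sho^\se e^{\nu f_j}$. Here each branch is repeated a number of times depending only on its irreducible component of $\Lambda$.

\begin{proposition}\label{pro:sys}
Let $\shp$ be a $\shd^\se$-module with exponents in $\Lambda$, which is a direct summand of $(\sho^\se)^N$ over $\sho^\se$. Then $\shp$ is the module of a system.
\end{proposition}

\begin{proof}
Write $\shp=(\sho^\se)^N\Pi$. The formula $\frac1{2\pi i}\oint_{|z-1|=1/2}(z-\Pi)^{-1}dz$ lifts $\Pi$ to an idempotent over $\sho^\flat$. The column $m$ of generators satisfies $dm=((d\Pi)\Pi+A)m$, and we lift $A$ so that $A=\Pi A\Pi$. Then $\Pi d-A$ is a sequence of holomorphic connections on the images of $\Pi$, with negligible curvature. Let $T(x,y)$ be $\Pi(y)$ followed by parallel transport along the segment from $y$ to $x$. It is holomorphic in $(x,y)$.

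\smallskip\noindent(a) We claim that $\vv_{(x,y)}(T)\le2C|x-y|$, where $C$ bounds $|u|$ on $\Lambda$. Locally off $\Delta$ there is a subexponential frame, with subexponential inverse, in which the connection is $d-\operatorname{diag}(\nu\,df_j)$ up to a negligible term. By Gronwall's lemma, transport along a path avoiding $\Delta$ has growth at most $C$ times its length, uniformly for nearby paths.

If $x,y\notin\Delta$, the complex line through them contains such a path from $y$ to $x$, of length at most $2|x-y|$. As holomorphic connections on a line are flat, the claim holds at $(x,y)$. It extends across the hypersurface $(\Delta\times U)\cup(U\times\Delta)$ by the maximum principle on arbitrarily small discs.

\smallskip\noindent(b) The difference $T(x,0)T(0,y)-T(x,y)$ is an integral, over the triangle with vertices $0,x,y$, of the curvature multiplied by three transports along segments. By (a) it is negligible near $0$. Write $\Pi(0)=\Psi_0Z_0$ with $Z_0\Psi_0=1$, and set $\Psi(x)=T(x,0)\Psi_0$ and $Z(y)=Z_0T(0,y)$. Then $Z\Psi=1$, $\Psi Z=\Pi$, and $\Psi(x)Z(y)-T(x,y)$ is negligible. So $(\Psi,Z)$ is a system. Differentiating in $x$ at $x=y$ shows that its module is $\shp$.
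\end{proof}

Let $V=\K^r$ be a Stokes datum. A system \emph{realizes} $V$ if, for each $x$, a basis $(b_j)$ splitting $|\cdot|_x$ and its dual basis satisfy
\begin{equation}\label{eq:real}
\vv_x(\Psi b_j)\le|b_j|_x,\qquad\vv_x(b_j^*Z)\le-|b_j|_x.
\end{equation}
Together with $Z\Psi=1$, these inequalities imply \eqref{eq:type} with the constant of (S1). They also give $\vv(\Psi(x)w)=|w|_x$.

The module of such a system depends only on $V$, and we denote it by $\shp_V$. It is the sheaf of rows $\psi$ with $\vv_x(\psi w)\le|w|_x$ for all $x$ and all nonzero $w\in V$, modulo those for which the inequalities are strict.

\begin{lemma}\label{lem:ff}
For germs of Stokes data realized by systems, $\Hom(V',V)\simeq\shHom_{\shd^\se}(\shp_V,\shp_{V'})_0$.
\end{lemma}

\begin{proof}
Let $g$ be as in Lemma~\ref{lem:mor}. As $\Psi,Z,\Psi',Z'$ all satisfy $\vv_0\le0$, the entries of $g$ lie in $\mathfrak o$. For the same reason, the morphism vanishes near $0$ exactly when $g$ is negligible. So it is given by a unique matrix $g$ over $\K$. By \eqref{eq:real}, $\Psi gZ'$ is subexponential if and only if $g$ is a morphism of Stokes data.
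\end{proof}

\subsection{From systems to Stokes data}

\begin{theorem}\label{thm:finite}
Assume that the module of a system has exponents in $\Lambda$. Then, after a change of basis of $\sC^r$, the system realizes a Stokes datum along $\Lambda$.
\end{theorem}

\begin{proof}
Set $E=\sC^r$ and $|w|_x=\vv(\Psi(x)w)$, and similarly on exterior powers of $E$. By \eqref{eq:type}, these functions are uniformly Lipschitz in $x$ when finite. We say that a basis splits $|\cdot|_x$ if $|\sum c_jb_j|_x=\max_j(\vv(c_j)+|b_j|_x)$. Hadamard's inequality gives
\begin{equation}\label{eq:had}
|b_1\wedge\dots\wedge b_r|_x\le\textstyle\sum_j|b_j|_x,
\end{equation}
and by Cramer's rule equality holds exactly for splitting bases. By Lemma~\ref{lem:mor}, locally off $\Delta$ a single basis splits all the $|\cdot|_x$, with $|b_j|_x=\re f_j(x)$.

\smallskip\noindent(a) We cover a neighborhood of $0$ by finitely many sectors. On a resolution of a Galois closure of $\pi$, the branches $f_1,\dots,f_r$ become holomorphic functions. By Hironaka's theorem (see~\cite[\S4]{BM88}), there is then a proper surjective real analytic map $\sigma\colon\widetilde U\to U$ from a manifold, with the following properties. The functions $\re f_j$ pull back to real analytic functions $h_j$. Locally, in suitable coordinates $y$, each nonzero difference $h_i-h_j$ is a monomial times a unit, and $\sigma^{-1}\Delta$ lies in the coordinate hyperplanes.

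Center such coordinates at a point of $\sigma^{-1}(0)$. All the $h_j$ vanish there, so the monomials are not constant. For $\varepsilon>0$ and $y\in(0,\varepsilon/2)^{2n}$, consider the broken line from $0$ to $y$ to $y^1=(\varepsilon,\dots,\varepsilon)$, each segment being parameterized by $[0,1]$. Along it, the logarithmic derivative of a nonconstant monomial is at least $1/2$, and that of a unit is $O(\varepsilon)$. So, for $\varepsilon$ small, each $h_i-h_j$ is zero or strictly monotone on all these lines. The same holds in the other orthants. By properness, the images of finitely many closed cubes such as $[0,\varepsilon/2]^{2n}$ cover a neighborhood of $0$.

\smallskip\noindent(b) We show that a single basis splits $|\cdot|_x$ on the image of such a cube. Number the functions so that $h_1\ge\dots\ge h_r$ on the orthant, and set $x^1=\sigma(y^1)$. Choose a basis $(b_j)$ which is orthonormal for the Hermitian norms $\|\Psi_\nu(0)\cdot\|$, and orthogonal for $\|\Psi_\nu(x^1)\cdot\|$ with decreasing lengths. Then
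\[
\textstyle\sum_{j\le k}|b_j|_{x^1}=\max\bigl\{|w|_{x^1}-|w|_0;\ w\in\bigwedge^kE,\ |w|_0\text{ finite}\bigr\}.
\]
On a broken line minus its origin, the function $|w|-(h_1+\dots+h_k)$ is locally a maximum of finitely many functions, each constant or strictly decreasing. So it is nonincreasing, and if it is constant on an interval it stays constant afterwards. Using a local splitting basis, we can choose $w$ so that it is constant on an interval arbitrarily close to the origin. The maximum above is therefore $\sum_{j\le k}h_j(y^1)$. Hence $|b_j|_{x^1}=h_j(y^1)$.

The function $|b_j|-h_j$ thus vanishes at both ends of each broken line. In between, it is locally a maximum of finitely many functions, each constant or strictly monotone. Such a function is constant near any local maximum. It follows that $|b_j|\le h_j$ on the whole line. The case $k=r$ above gives $|b_1\wedge\dots\wedge b_r|=\sum h_j$. By \eqref{eq:had} and continuity, $(b_j)$ splits $|\cdot|_{\sigma(y)}$ with values $h_j(y)$, for all $y$ in the closed cube.

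\smallskip\noindent(c) Choose coordinates on $E$ in which $\Psi_\nu(0)$ is an isometry, and set $V=\K^r\subset E$. The finitely many bases from (b) have entries in $\mathfrak o$. Replace these entries by their representatives in $\K$. The vectors change by terms with $|\cdot|_x<-c$ near $0$, for some $c>0$. So the conclusion of (b) still holds near $0$. Hence each $|\cdot|_x$ is split by a basis of $V$, with values $\re f_j(x)$. Conditions (S1) and \eqref{eq:real} now follow from \eqref{eq:type}.

It remains to check (S2). Let $(b_j)$ be a basis of $E$ splitting $|\cdot|_x$, with values $\re f_j(x)$, on a ball $W$ off $\Delta$. The $\K$-span of its entries has a basis $(\lambda_l)$ which splits the filtration given by $\vv$. Write $b_j=\sum_l\lambda_lw_{jl}$ with $w_{jl}\in V$. As $|\cdot|_x$ is split by a basis of $V$, one has $|\lambda_lw_{jl}|_x\le|b_j|_x$. In the expansion of $\det(b_j)$, some term has growth at least $\vv(\det(b_j))$. By \eqref{eq:had}, the corresponding vectors $w_j\in V$ split $|\cdot|_x$ for all $x\in W$, with $|w_j|_x=\re f_j(x)+c_j$ for constants $c_j$. But $|w_j|_x$ is always one of the numbers $\re f_i(x)$. Since different sheets have different differentials, $c_j=0$.
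\end{proof}

\subsection{From Stokes data to systems}

We use two classical theorems on a bounded pseudoconvex domain $D$.

By Ohsawa--Takegoshi~\cite{OT87}, a holomorphic function on a slice $\{x=x^1\}$ of $D\subset U\times\C^r$ extends holomorphically to $D$, its $L^2$ norm being multiplied by at most a constant depending only on $U$. This holds for any plurisubharmonic weight.

By Skoda~\cite{Sko72}, if $g=(g_1,\dots,g_m)$ is holomorphic on $D\subset\C^n$, with $m>n$ and $I=\int_D|g|^{-4n-2}<\infty$, then $\sum a_ig_i=1$ for holomorphic functions $a_i$ with $\int_D|a|^2|g|^{-4n}\le2I$.

\begin{theorem}\label{thm:real}
Every Stokes datum is realized by a system.
\end{theorem}

\begin{proof}
Let $V=\K^r$, so that its elements are sequences of vectors in $\C^r$. For each $x$ choose a basis $(b_j)$ splitting $|\cdot|_x$. For $\ell\in(\C^r)^*$, set
\[
N^x_\nu(\ell)=\max_j\bigl(\nu^{-1}\log|\ell(b_{j,\nu})|-|b_j|_x\bigr).
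\]
Call a sequence of functions $N_\nu(x,\ell)$ \emph{$\eta$-accurate} if
\[
\lim\,\sup_{\ell\ne0}|N_\nu(x_\nu,\ell)-N^x_\nu(\ell)|\le\eta\quad\text{whenever }x_\nu\to x.
\]
All the functions considered are continuous for $\ell\ne0$, and satisfy $N_\nu(x,c\ell)=N_\nu(x,\ell)+\nu^{-1}\log|c|$. We shrink $U$ finitely many times without mention.

\smallskip\noindent(a) We construct a $0$-accurate sequence which is plurisubharmonic in $(x,\ell)$. As in~\cite{Dem92}, we glue local pieces by taking their maximum. Fix $\eta>0$. Cover $\Delta\cap\overline U$ by finitely many balls $B(a,2\eta)$ with $a\in\Delta$. On $\overline B(a,4\eta)$ take the piece
\[
N^a_\nu(\ell)+C\eta\bigl(6-|x-a|^2/\eta^2\bigr),
\]
with $C$ as in (S1). In the limit it is at least $N^x$ on $B(a,2\eta)$, and at most $N^x-6C\eta$ on $\partial B(a,4\eta)$. Cover the rest of $\overline U$ by finitely many balls $B(a,r_a/2)$ such that (S2) holds near $\overline B(a,r_a)$. On $\overline B(a,r_a)$ take the piece
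\[
\max_j\bigl(\nu^{-1}\log|\ell(b_{j,\nu})|-\re f_j(x)\bigr)-\kappa|x-a|^2/r_a^2,
\]
with the basis given by (S2). Here $\kappa>0$ is smaller than $C\eta$ and than all the $\eta r_a^2$.

Let $N_\nu$ be the maximum of the pieces defined at $x$. In the limit it is at least $N^x-\kappa/4$, while each piece is at most $N^x-\kappa$ on the boundary of its ball. So, for most $\nu$, no piece contributes near that boundary. The sequence $N_\nu$ is $O(\eta)$-accurate, and
\[
dd^cN_\nu\ge-\bigl(\eta+C\eta^{-1}\mathbf 1_{\Delta_\eta}\bigr)\,dd^c|x|^2,
\]
where $\Delta_\eta$ is the closed $4\eta$-neighborhood of $\Delta$. As $\Delta$ is a complex hypersurface, $\Delta_\eta$ has volume $O(\eta^2)$. Average $N_\nu$ in $x$ over balls of volume $\eta^{1/2}$. The lower bound becomes $-O(\eta^{1/2})\,dd^c|x|^2$. After adding $O(\eta^{1/2})|x|^2$, we get a plurisubharmonic sequence which is $O(\eta^{1/4n})$-accurate.

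So for each $k$ there is a $1/k$-accurate plurisubharmonic sequence $N^{(k)}$. Let $k(\nu)$ be the largest $k\le\nu$ such that $|N_\nu^{(k)}-N_\nu^{(i)}|\le3/i$ for all $i\le k$. Then $k(\nu)\to\infty$, and $N_\nu=N_\nu^{(k(\nu))}$ is as required.

\smallskip\noindent(b) The sum $\Sigma=f_1+\dots+f_r$ is holomorphic on $U$, and $\sum_j|b_j|_x=\re\Sigma(x)$. The domain $D_\nu=\{N_\nu<0\}$ is bounded and pseudoconvex. Using its fibers, define Hermitian norms on $\C^r$ by
\[
\|w\|_x^2=e^{-2\nu\re\Sigma(x)}\int_{D_{\nu,x}}|\ell(w)|^2\,d\ell.
\]
Let $x_\nu\to x$. Up to dilations by $e^{o(\nu)}$, the fiber at $x_\nu$ is the polydisc $|\ell(b_j)|<e^{\nu|b_j|_x}$. Hence, uniformly in the $c_j$ and $w_j$,
\begin{equation}\label{eq:norm}
\begin{aligned}
\textstyle\|\sum_jc_jb_j\|_{x_\nu}&=e^{o(\nu)}\max_j|c_j|e^{\nu|b_j|_x},\\
\|w_1\wedge\dots\wedge w_r\|_{x_\nu}&=e^{o(\nu)}|e^{\nu\Sigma(x_\nu)}\det(w_j)|.
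\end{aligned}
\end{equation}

Let $H_\nu$ be the Hilbert space of holomorphic maps $s\colon U\to\C^r$ with $\int\|s(x)\|_x^2<\infty$. By \eqref{eq:norm} and the mean value inequality on balls of radius $1/\nu$, the evaluation $H_\nu\to(\C^r,\|\cdot\|_x)$ has norm at most $e^{o(\nu)}$, locally uniformly in $x$.

Conversely, given $x^1$ and $w$, extend the function $\ell\mapsto\ell(w)$ from the fiber at $x^1$ to $D_\nu$, by Ohsawa--Takegoshi with weight $2\nu\re\Sigma$. The component of degree one in $\ell$ has smaller norm, since the fibers are circled. It is $\ell(s(x))$ for some $s\in H_\nu$ with $s(x^1)=w$ and $\|s\|\le\mathrm{const}\,\|w\|_{x^1}$. So all $r$ singular values of the evaluation map are $e^{o(\nu)}$, uniformly on a smaller ball $U'$.

\smallskip\noindent(c) Take series in an orthonormal basis of $H_\nu$ with independent standard complex Gaussian coefficients. By (b), such a series $s$ converges almost surely on $U'$, and $\int_{U'}\|s\|_x^2$ has subexponential expectation. Let $m=2n+2$. Let $S_1,\dots,S_m$ be $r\times r$ matrices whose columns are independent series of this kind, and set $g_i=e^{\nu\Sigma}\det S_i$.

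By (b) and \eqref{eq:norm}, $|g_i(x)|$ has the law of $e^{o(\nu)}|\det G|$ for a standard Gaussian matrix $G$. The variable $|\det G|^2$ is a product of independent Gamma variables of parameters $1,\dots,r$. So its negative moments of order less than $1$ are finite. Since
\[
|g|^{-4n-2}\le\textstyle\prod_i|g_i|^{-2(2n+1)/m},
\]
the integral $\int_{U'}|g|^{-4n-2}$ has subexponential expectation. By Markov's inequality, we can choose the $S_i$ so that this integral and the $L^2$ norms of all the columns are subexponential. On a smaller ball, the norms $\|\cdot\|_x$ of the columns and the functions $g_i$ are then uniformly subexponential. Skoda's theorem gives subexponential functions $a_i$ with $\sum a_ig_i=1$.

Let $Z=(S_1,\dots,S_m)$, and let $\Psi$ be the column of blocks $a_ie^{\nu\Sigma}\operatorname{adj}(S_i)$. Then $Z\Psi=1$. The bound for $Z$ in \eqref{eq:real} follows from \eqref{eq:norm}. An entry of $\Psi w$ is $a_ie^{\nu\Sigma}$ times the determinant of $w$ and $r-1$ columns of $S_i$. By \eqref{eq:norm} and Hadamard's inequality it is at most $e^{o(\nu)}\|w\|_x$, which is the bound for $\Psi$.
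\end{proof}

\section{Riemann--Hilbert correspondence}\label{se:RH}

We now microlocalize the modules $\shp_V$, identify the result with $\shq(F_V)$, and deduce the main theorem.

\subsection{Microlocalization}

For a Stokes datum $V$ in an adapted chart, set
\[
\shm_V=\shw^\se\otimes_{\pi^{-1}\shd^\se}\pi^{-1}\shp_V.
\]

\begin{proposition}\label{pro:div}
The module $\shm_V$ is supported on $\Lambda$, and $\shp_V\isoto\pi_*\shm_V$.
\end{proposition}

\begin{proof}
By Proposition~\ref{pro:stokes}~(ii) and a translation, it suffices to consider the stalks above $x=0$, when $p=(0,0)$ is the only point of $\Lambda$ there. Let $(\Psi,Z)$ realize $V$. Since $u$ is small on $\Lambda$ near $p$, conditions (S1) and \eqref{eq:type} hold near $0$ with any given constant $\varepsilon>0$.

Suppose that $\vv_{(x,y)}(G)\le\varepsilon|x-y|$. Cauchy's inequality on polydiscs of radius $|\beta|/(\sqrt n\,\varepsilon\nu)$ gives, near $0$ and for $\delta$ small,
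\begin{equation}\label{eq:cauchy}
\bigl|(\nu^{-1}\partial_y)^\beta G(x,y)\bigr|_{y=x}\le e^{o(\nu)}(e\sqrt n\,\varepsilon)^{|\beta|},\quad\text{uniformly for }|\beta|\le\delta\nu.
\end{equation}

Let $q=(0,u^0)$ and $D=\nu^{-1}\partial_x-u^0$. Call a sequence of differential operators $P=\sum_{|\alpha|\le\delta\nu}a_\alpha(x)D^\alpha$ \emph{admissible of radius $R$} if $|a_\alpha|\le e^{o(\nu)}R^{-|\alpha|}$ near $0$, uniformly in $\alpha$. Its symbol $\sum a_\alpha(u-u^0)^\alpha$ defines an element of $\shw^\se_q$. By Lemma~\ref{lem:eval} and Taylor expansion every element is obtained in this way, with $\delta$ as small as we wish.

For $\delta$ small, composition of operators induces the product of $\shw^\se_q$. Indeed, the product of two symbols is a polynomial of degree at most $\delta\nu$ in $\h$, which Lemma~\ref{lem:eval} evaluates at $1/\nu$ without truncation. Below we first fix $R$, then take $\varepsilon\ll R$, and finally take $\delta$ small. By Leibniz's formula and \eqref{eq:cauchy}, if the $a_\alpha$ are matrices bounded as above, then $\sum a_\alpha\Psi D^\alpha Z$ is admissible of radius $R/2$. Here and below, products denote compositions of operators.

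Let $m$ be the column of generators of $\shp_V$ given by the rows of $\Psi$. It satisfies $\Psi Zm=m$ and $\Psi\partial_iZm=0$.

\smallskip\noindent(a) Assume $q\ne p$, say $\lambda=u_1^0\ne0$. For $k=\lfloor\delta\nu\rfloor$ and $P=\sum_{j<k}\lambda^{-j-1}(-D_1)^j$, one has
\[
(\Psi PZ)(\Psi\nu^{-1}\partial_1Z)=\Psi Z-\Psi(-D_1/\lambda)^kZ.
\]
The last term is $2^{-k}$ times an admissible operator, so it vanishes in $\shw^\se_q$. Hence $m=0$ at $q$.

\smallskip\noindent(b) Assume $q=p$, and let $P$ be admissible of radius $R$. Write $P\Psi=\sum c_\gamma D^\gamma$. By \eqref{eq:cauchy} for $\Psi(y)Z(x)$, one has $|c_\gamma Z|\le e^{o(\nu)}(R/2)^{-|\gamma|}$. Since $Z\Psi=1$,
\[
P\Psi Z=\sum_\gamma(c_\gamma Z)\Psi D^\gamma Z=c_0Z+\sum_iQ_i\,\Psi D_iZ
\]
with admissible operators $Q_i$. So $Pm=(c_0Z)m$, and $(\shp_V)_0\to(\shm_V)_p$ is surjective.

For $\psi\in(\shp_V)_0$, apply \eqref{eq:cauchy} to $\psi(y)Z(x)$. It shows that $P(\psi)Z$ is subexponential, and negligible if $\psi Z$ or the symbol of $P$ is. So the action of $\shd^\se$ on $(\shp_V)_0$ extends to $\shw_p^\se$. This gives a left inverse to the map above.
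\end{proof}

In particular, $\shm_V$ is holonomic. Where $\Lambda$ is a graph, $\shw^\se\otimes_\shw\shl\simeq\sho^\se e^{\nu f}$.

\subsection{Comparison of actions}

\begin{proposition}\label{pro:comp}
There is an isomorphism $\shm_V\simeq\shq(F_V)$, functorial in $V$ and linear over $\K$ and $\shw$.
\end{proposition}

\begin{proof}
(a) The map $V^*\otimes\sho^\flat_0\to\shHom(F_V,\sho^\flat)_0$ is injective by analytic continuation. The operator $\partial_t-\nu$ is surjective on $\sho^\flat_0$: a preimage of $g$ is $-\int_t^ce^{\nu(t-s)}g(x,s)\,ds$, for small $c>0$. By Proposition~\ref{pro:stokes}~(iii), $\shq(F_V)_p$ is thus the space of morphisms $F_V\to\sho^\flat$ of the form
\[
w\mapsto e^{\nu t}\psi(x)w,
\]
modulo those which extend to the constant sheaf $V$. The formula defines a morphism exactly when $\vv_x(\psi w)\le|w|_x$ near $0$ for all $w$. It extends exactly when $\vv_0(\psi)<0$. So $\shq(F_V)_p=(\shp_V)_0$.

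The same formula defines a morphism of sheaves $\pi^{-1}\shp_V\to\shq(F_V)$ on $\Lambda$. At each point, it is the projection onto the corresponding summand in Proposition~\ref{pro:stokes}~(ii). By Proposition~\ref{pro:div}, so is $\pi^{-1}\shp_V\to\shm_V$. This gives a $\K$-linear isomorphism.

\smallskip\noindent(b) A section of $\shm_V$ which vanishes generically is zero, by unique continuation in $\sho^\se$. So it is enough to check $\shw$-linearity generically. After replacing $t$ by $t+f(x)$, we may assume that $F_V=\K_{\{\re t<0\}}$ and $\shm_V=\sho^\se$. Let $P=\sum a_{j,\alpha}(x)u^\alpha\h^j\in\shw(0)$.

Suppose that $\theta$ is holomorphic on $\{\re t<0\}$ near $0$. The action of $P$ on its class modulo $\sho_0$ is given by the Bony--Schapira operator (see~\cite{BS76} and~\cite[Ch.~III]{KK81}):
\begin{equation}\label{eq:BS}
P\theta=\sum a_{j,\alpha}(x)\,\partial_x^\alpha I^{j+|\alpha|}\theta,\qquad I\theta=\int_{-c}^t\theta(x,s)\,ds,
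\end{equation}
for small $c>0$. This formula also holds for a bounded sequence $\theta$, that is, for a function with values in $\ell^\infty$. Indeed, let $d$ be the difference of representatives of its two sides. For each continuous linear form $\lambda$ on $\ell^\infty$, the function $\lambda\circ d$ extends across $0$, by functoriality and the scalar case. By the theorems of Baire and Montel, it extends to a fixed ball with a bound proportional to $\|\lambda\|$. So $d$ extends as a bounded sequence.

By $\mathfrak o$-linearity it remains to treat $\theta=e^{\nu t}g(x)$, with $g$ a bounded sequence. Let $\sum g_j\h^j$ be the restriction to $u=0$ of the product $Pg$ in $\shw^\flat$, and set $\hat g=\sum_{j\ge1}g_js^{j-1}/(j-1)!$. Then \eqref{eq:BS} equals
\[
e^{\nu t}\Bigl(g_0+\int_0^{t+c}e^{-\nu s}\hat g(x,s)\,ds\Bigr).
\]
Replacing the upper limit by $c$ changes this by a sequence bounded near $0$. By termwise integration, the bracket then differs from $\sum_{j<\delta\nu}g_j\nu^{-j}$ by a negligible term, for $\delta$ small. By Lemma~\ref{lem:eval}, this sum is the action of $P$ on $g\in\shm_V$.
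\end{proof}

\begin{lemma}\label{lem:auto}
A morphism of sheaves between holonomic $\shw^\se$-modules which is linear over $\K$ and $\shw$ is linear over $\shw^\se$.
\end{lemma}

\begin{proof}
By Definition~\ref{def:hol}~(ii) and unique continuation, this can be checked generically. So we may assume that $\Lambda$ is the zero section and that the morphism is an endomorphism $\theta$ of $\sho^\se$. By Proposition~\ref{pro:div}, it suffices to prove that $\theta$ is $\sho^\se$-linear.

For $g\in\sho^\se$, represent $d=\theta(g)-g\theta(1)$ by a sequence near a small closed ball. Let $x_\nu$ be a point of the ball where $|d_\nu|$ is largest, and let $a\in\K^n$ be the class of $(x_\nu)$. Write $g=g(a)+\sum(x_i-a_i)g_i$ with $g_i\in\sho^\se$. As $\theta$ commutes with $\K$ and with the coordinates,
\[
d=\textstyle\sum_i(x_i-a_i)\bigl(\theta(g_i)-g_i\theta(1)\bigr).
\]
Hence $d_\nu(x_\nu)$ is negligible, and $d=0$ inside the ball.
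\end{proof}

\subsection{The equivalence}

\begin{theorem}\label{thm:RH}
For any closed Lagrangian subvariety $\Lambda$ of a complex symplectic manifold $X$, the functor $\shq$ induces a $\K$-linear equivalence of stacks
\[
\shq\colon\Perv_\Lambda(\K)^{\mathrm{op}}\isoto\Hol(\stkw^\se_X).
\]
It preserves multiplicities.
\end{theorem}

\begin{proof}
Let $F$ be perverse. In an adapted chart it is locally of the form $F_V$, by Proposition~\ref{pro:stokes}. By Proposition~\ref{pro:comp}, the actions of $\K$ and $\shw$ on $\shq(F)$ extend to a structure of holonomic $\shw^\se$-module, with the multiplicities of $F$. By Lemma~\ref{lem:auto}, this structure is unique and is preserved by morphisms and by changes of charts. So $\shq$ takes values in $\Hol(\stkw_X^\se)$.

It remains to show that $\shq$ is an equivalence on stalks. By adjunction and Proposition~\ref{pro:div},
\[
\shHom_{\shw^\se}(\shm_V,\shm_{V'})_p\simeq\shHom_{\shd^\se}(\shp_V,\shp_{V'})_0.
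\]
Full faithfulness thus follows from Theorem~\ref{thm:real}, Lemma~\ref{lem:ff} and Proposition~\ref{pro:stokes}~(iv).

Let $\shm$ be holonomic, and take a chart as in Definition~\ref{def:hol}~(ii). The $\shd^\se$-module $\pi_*\shm$ has exponents in $\Lambda$. By Proposition~\ref{pro:sys} and Theorem~\ref{thm:finite}, it is isomorphic to some $\shp_V$. The induced morphism $\shm_V\to\shm$ becomes invertible after applying $\pi_*$. As $\pi$ is finite on $\Lambda$, it is invertible.
\end{proof}

\begin{remark}
It follows that holonomic $\stkw^\se_X$-modules are locally finitely presented, and that they satisfy Definition~\ref{def:hol}~(ii) in every adapted chart.
\end{remark}

\section{Deformation-quantization modules}\label{se:DQ}

In this last section we attach a perverse microsheaf to every holonomic $\stkw_X$-module, and show that no information is lost for regular modules.

\subsection{The solution functor}

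A $\stkw_X$-module $\shn$ is holonomic along $\Lambda$ if it is coherent and supported on $\Lambda$. We write $\shn^\se=\stkw_X^\se\otimes_{\stkw_X}\shn$.

Let $\sho^\h(0)\subset\shw(0)$ and $\sho^\h\subset\shw$ be the rings of symbols independent of $u$, and let $\shd^\h$ be generated by $\sho^\h$ and the $u_i$. We use the following consequence of the division theorem~\cite[Ch.~II, \S2.2]{SKK73}: if the support of a coherent $\shw(0)$-module is finite over $U$, then its direct image is coherent over $\sho^\h(0)$.

\begin{lemma}\label{lem:proj}
Let $\shn$ be holonomic along $\Lambda$, and take an adapted chart at $p$.
\begin{itemize}
\item[(i)] Near $p$, one has $\shw\otimes_{\pi^{-1}\shd^\h}\pi^{-1}\pi_*\shn\isoto\shn$.
\item[(ii)] Near $0$, the $\sho^\h$-module $\pi_*\shn$ is a direct summand of some $(\sho^\h)^N$.
\item[(iii)] The module $\sho^\se\otimes_{\sho^\h}\pi_*\shn$ has exponents in $\Lambda$, with the multiplicities of $\shn$.
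\end{itemize}
\end{lemma}

\begin{proof}
Let $\shn_0\subset\shn$ be a coherent $\shw(0)$-lattice near $p$.

\smallskip\noindent(i) Choose a column $m$ of generators of $\pi_*\shn_0$ over $\sho^\h(0)$, with relations $Lm=0$, and write $u_im=A_im$. These equations define a coherent $\shw(0)$-module mapping onto $\shn_0$. By the division theorem and Nakayama's lemma, its stalk at $p$ is generated by $m$ over $\sho^\h(0)$. So the map is injective at $p$, and hence near $p$.

\smallskip\noindent(ii) The Fitting ideals of $(\pi_*\shn)_0$ are stable under the derivations $\partial_i$. Any nonzero germ of $\sho^\h$ has a derivative whose leading coefficient in $\h$ does not vanish at $0$, and this derivative is invertible. So each Fitting ideal is zero or the unit ideal, and the module is projective.

\smallskip\noindent(iii) Filter $\shn_0/\h\shn_0$ by the powers of the ideal of $\Lambda$, and enlarge $\Delta$ so that the graded pieces are locally free off $\Delta$. There, the summand of $\pi_*\shn_0$ on the sheet of $f_j$ is free. Its rank $r$ is the multiplicity of $\shn$. In a basis adapted to the filtration, $u_i-\partial_if_j$ acts by a matrix which is strictly triangular modulo $\h$.

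Pass to $\sho^\se$, twist by $e^{-\nu f_j}$, and rescale the basis by successive powers of $\nu^{1/r}$. The connection matrices become $O(\nu^{1-1/r})$. By Gronwall's lemma, parallel transport is subexponential. By part (b) of the proof of Proposition~\ref{pro:sys}, it trivializes the module.
\end{proof}

\begin{theorem}\label{thm:Sol}
The functor $\shn\mapsto\shn^\se$ is exact and faithful on holonomic $\stkw_X$-modules along $\Lambda$, and takes values in $\Hol(\stkw^\se_X)$. Hence there is a faithful functor
\[
\Sol\colon\Hol(\stkw_X)^{\mathrm{op}}\to\Perv_\Lambda(\K)
\]
which preserves multiplicities and satisfies $\shq(\Sol(\shn))\simeq\shn^\se$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:proj}, Proposition~\ref{pro:sys} and Theorem~\ref{thm:finite}, one has locally $\sho^\se\otimes_{\sho^\h}\pi_*\shn\simeq\shp_V$ and $\shn^\se\simeq\shm_V$ for a Stokes datum $V$. So $\shn^\se$ is holonomic, and by Proposition~\ref{pro:div}
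\begin{equation}\label{eq:base}
\pi_*\shn^\se\simeq\sho^\se\otimes_{\sho^\h}\pi_*\shn.
\end{equation}
Exactness and faithfulness follow, as the modules $\pi_*\shn$ are projective. Now apply Theorem~\ref{thm:RH}.
\end{proof}

\subsection{Regular holonomic modules}

A holonomic $\stkw_X$-module is \emph{regular} if it locally has a lattice $\shn_0$ such that the ideal of $\Lambda$ annihilates $\shn_0/\h\shn_0$ (see~\cite{KS08} and~\cite[\S A.2]{DK11}). Near a smooth point of $\Lambda$, a regular module is a finite sum of copies of $\shl$ (see~\cite{DS07}). We shall only use that this holds generically.

\begin{theorem}\label{thm:ff}
For regular holonomic $\stkw_X$-modules $\shn$ and $\shn'$ along $\Lambda$, one has
\[
\K\otimes_\kk\shHom_{\stkw_X}(\shn,\shn')\isoto\shHom_{\Perv_\Lambda(\K)}(\Sol(\shn'),\Sol(\shn)).
\]
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:RH}, the target is $\shHom_{\stkw_X^\se}(\shn^\se,\shn'^\se)$. The statement holds generically, since $\shl$ and $\shl^\se$ have endomorphisms $\kk$ and $\K$. Take an adapted chart at $p$, and enlarge $\Delta$ so that both modules are sums of copies of $\shl$ off $\Delta$. There, $\shHom_\shw(\shn,\shn')$ is a local system of finite rank over $\kk$. Its space of sections $H$ is compatible with extension of scalars to $\K$. A morphism which vanishes generically is zero, so the map of the statement is injective.

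Let $\theta\colon\shn^\se\to\shn'^\se$ be a morphism near $p$. Off $\Delta$, write $\theta=\sum c_l\theta_l$, with $\theta_l\in H$ and with $c_l\in\K$ linearly independent over $\kk$. By Lemma~\ref{lem:proj}~(ii) and \eqref{eq:base}, we may view $\theta$ as a matrix over $\sho^\se(U)$, and the $\theta_l$ as matrices over $\sho^\h(U\setminus\Delta)$.

Choose linear coordinates $(x_1,x')$ and small radii such that the set $\{|x_1|=\varepsilon,\ |x'|\le\varepsilon'\}$ misses $\Delta$. For $|x'|\le\varepsilon'$ and $k\ge0$, Cauchy's theorem gives in $\K$
\[
0=\oint_{|x_1|=\varepsilon}x_1^k\,\theta\,dx_1=\sum_lc_l\oint_{|x_1|=\varepsilon}x_1^k\,\theta_l\,dx_1.
\]
The integrals on the right have entries in $\kk$, so they all vanish. Hence each coefficient in $\h$ of $\theta_l$ extends holomorphically to $\{|x_1|<\varepsilon,\ |x'|<\varepsilon'\}$. By the maximum principle the bounds \eqref{eq:gev} persist. The extended matrices define $\shd^\h$-linear maps $\pi_*\shn\to\pi_*\shn'$, by analytic continuation. By Lemma~\ref{lem:proj}~(i) they come from morphisms $\theta_l\colon\shn\to\shn'$ near $p$, and $\theta=\sum c_l\theta_l$.
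\end{proof}

\begin{corollary}
Assume that $\Lambda$ is compact. Two regular holonomic $\stkw_X$-modules along $\Lambda$ are isomorphic if and only if their microsheaves of solutions are isomorphic.
\end{corollary}

\begin{proof}
By compactness, $\K\otimes_\kk\Hom(\shn,\shn')\simeq\Hom(\Sol(\shn'),\Sol(\shn))$. A morphism of holonomic $\stkw_X$-modules is invertible as soon as it is generically invertible. This means that finitely many determinants do not vanish, one for each irreducible component of $\Lambda$. As $\kk$ is infinite, this condition can be met over $\kk$ if it can be met over $\K$.
\end{proof}

\begin{example}\label{ex:irr}
On $T^*\C$, the module $\shn=\shw/\shw(u^2-\h)$ is holonomic along the zero section. There is no nonzero morphism from $\shn$ to $\shl=\sho^\h$, since $g=\h g''$ forces $g=0$. On the other hand, every perverse microsheaf on a smooth Lagrangian is locally a sum of copies of one object. So no extension of scalars can embed all holonomic $\stkw_X$-modules fully faithfully in perverse microsheaves. Here the solutions $e^{\pm\sqrt\nu\,x}$ are subexponential, and $\shn^\se\simeq(\shl^\se)^2$.
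\end{example}

\end{document}
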